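\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{mcor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{fact}[lem]{Fact}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\eps{\varepsilon}
\def\cP{{\mathcal P}}
\def\cK{{\mathcal K}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\hd{\dim_{\mathrm H}}
\def\Lip{\mathrm{Lip}}
\def\Sw{\'Swi\k{a}tek}

\begin{document}
\title{Universal staircases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jensen, Bak and Bohr conjectured that, in a family of critical circle maps, the parameters with irrational rotation number form a set of universal dimension. We prove this for critical points of every real order $\ell>1$, along with the scaling law for the steps of the devil's staircase and the universality of Shenker's constant.

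On the way we show that two smooth critical circle maps with the same real order and the same irrational rotation number are $C^1$ conjugate.
\end{abstract}

\section{Introduction}

The rotation number of $x\mapsto x+t-\frac1{2\pi}\sin 2\pi x$ is a continuous monotone function of $t$, with a step at every rational height. Jensen, Bak and Bohr \cite{JBB} found numerically that the steps wider than $\eps$ leave uncovered a length of order $\eps^{1-D}$, with $D\approx0.87$. They conjectured that $D$ is the same for all families with the same kind of critical point. \Sw{} \cite{Swi} proved that the steps have full measure, and Graczyk and \Sw{} \cite{GS} placed the Hausdorff dimension of their complement in $[\frac13,1)$. Our main result establishes the conjecture, whatever the order of the critical point.

\medskip

Fix a real number $\ell>1$. Put $\sigma(x):=x|x|^{\ell-1}$ and $\T:=\R/\mathbb Z$. We use the same letter for a circle map and its lift.

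\begin{defi}
A \emph{critical circle map of order $\ell$} is an increasing homeomorphism $f$ of $\T$ which is $C^\infty$ with $f'>0$ away from $0$, and which near $0$ equals $\psi\circ\sigma\circ\varphi$, for increasing $C^\infty$ local diffeomorphisms $\varphi,\psi$ with $\varphi(0)=0$.

A set of such maps is \emph{bounded} if this representation holds on a fixed neighbourhood of $0$, with uniform bounds on each derivative of $\varphi^{\pm1},\psi^{\pm1}$, and if $1/f'$ and each derivative of $f$ are uniformly bounded outside each neighbourhood of $0$.
\end{defi}

\begin{defi}
A \emph{family of order $\ell$} is a bounded set $(f_t)_{t\in[0,1]}$ of critical circle maps of order $\ell$ such that $(t,x)\mapsto f_t(x)$ is $C^1$, $\partial_tf_t>0$, $f_0(0)=0$ and $f_1(0)=1$.
\end{defi}

The \emph{model family} is
\begin{equation}\label{model}
f_t(x)=t+c_\ell\int_0^x|\sin\pi y|^{\ell-1}\,dy,
\end{equation}
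with $c_\ell$ chosen to give degree one. Its Schwarzian derivative $Sf_t$ is negative, and for $\ell=3$ it is the sine family above.

Write $\rho(f)$ for the rotation number. In any family, the level sets of $t\mapsto\rho(f_t)$ are points at irrational heights and non-degenerate intervals, the \emph{steps}, at rational heights. Let
$$\cI:=\{t\in[0,1]:\rho(f_t)\notin\mathbb Q\}.$$

\begin{thm}\label{thmDim}
For each $\ell>1$ there is $D_\ell\in(\frac13,1)$ such that, in every family of order $\ell$,
$$\hd(\cI)=D_\ell .$$
If the maps of the family have negative Schwarzian derivative then, as $\eps\to0$, the number of steps wider than $\eps$ is $\eps^{-D_\ell+o(1)}$ and the length they leave uncovered is $\eps^{1-D_\ell+o(1)}$. In this case the box dimension of $\cI$ is also $D_\ell$.
\end{thm}

\subsection{Changing the parameter}

Two staircases of the same order have more in common than a dimension. Given families $(f_t)$ and $(g_t)$, let $\Phi$ be the homeomorphism of $[0,1]$ which is affine on steps and satisfies $\rho(g_{\Phi(t)})=\rho(f_t)$.

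\begin{thm}\label{thmPar}
If the two families have the same order, then $\Phi$ has a finite, positive derivative at every point of $\cI$.
\end{thm}

Thus the H\"older exponent of the staircase at an irrational height depends only on that height and on $\ell$. We also obtain the scaling observed by Shenker \cite{She} at the golden mean.

\begin{mcor}\label{corShe}
Let $\rho$ have a continued fraction which is eventually periodic, with period $k$. Let $\Delta_j$ be the step whose height is the $j$th convergent of $\rho$. In every family of order $\ell$, the ratio $|\Delta_j|/|\Delta_{j+k}|$ converges to a number greater than $1$ which depends only on $\ell$, $\rho$ and $k$.
\end{mcor}

\subsection{Rigidity}

These statements about parameters rest on a statement in phase space, usually called the rigidity conjecture. Denote the convergents of the rotation number by $p_n/q_n$.

\begin{thm}\label{thmRig}
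Two critical circle maps with the same order $\ell>1$ and the same irrational rotation number are conjugate by a $C^1$ diffeomorphism $h$ fixing $0$. The derivative $h'$ is H\"older continuous at $0$. It is H\"older continuous on the whole circle if $\log q_n=O(n)$, hence for bounded type and for almost every rotation number.
\end{thm}

Renormalisation was proposed as the explanation of universality in \cite{FKS,ORSS}. When $\ell$ is an odd integer, Theorem~\ref{thmRig} is the outcome of work of de Faria and de Melo \cite{dFdM}, Yampolsky \cite{Yam}, Khanin and Teplinsky \cite{KT}, Guarino and de Melo \cite{GdM} and Guarino, Martens and de Melo \cite{GMdM}; it then holds even for $C^4$ maps. For analytic families, Yampolsky's hyperbolicity theorem also accounts for Shenker's scaling. Some arithmetic condition is needed for $h'$ to be globally H\"older \cite{dFdM,Avi}.

That theory passes through holomorphic dynamics, which is why the order has to be an integer. Gorbovickis and Yampolsky \cite{GY} perturbed it to reach orders close to odd integers, for bounded type. We know of no earlier proof of any of our four statements for general $\ell$.

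\subsection{Further remarks}

The plan in parameter space comes from the study of topological entropy in the quadratic family by Dobbs and Mihalache \cite{DM}. They measure the parameter change needed for the critical orbit to catch a topologically defined point, in terms of expansion in phase space. They do so in two families with the same combinatorics, and read off H\"older exponents and dimensions from the comparison. Their second family consists of tent maps. We compare two critical families, and then a family with its own return maps. Estimates like Lemma~\ref{lemCatch} go back to \cite{Swi,GS}.

What this plan needs is that expansion be the same in both families, and Theorem~\ref{thmRig} supplies this. The new ingredient in its proof is Lemma~\ref{lemPower}: pulling a vector field back by $\sigma$ lowers its $H^{3/2}$ energy, for every $\ell>1$. Up to lower-order terms, this energy is the Weil--Petersson norm \cite{NV}. The use of a contracting pull-back is inspired by Thurston's algorithm and by the transfer operators of \cite{LSvS}. Decay is extracted by Widman's hole-filling \cite{Wid}. The measure in Lemma~\ref{lemMeasure} is a $(-1)$-automorphic measure, whose role in perturbing diffeomorphisms was shown by Douady and Yoccoz \cite{DY}.

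We treat $C^\infty$ maps with one critical point, and we do not compute $D_\ell$.

\subsection{Structure}

The real bounds, which are the only substantial dynamical input, are recalled in \S\ref{sPrel}. The energy inequality is proven in \S\ref{sEnergy} and is used in \S\ref{sLin} to solve the linearised conjugacy equation. Theorems~\ref{thmRig} and~\ref{thmPar} follow in \S\ref{sProofs}. In \S\ref{sPar} we measure the steps and deduce Corollary~\ref{corShe} and Theorem~\ref{thmDim}.

\section{Preliminaries}\label{sPrel}

\subsection{Notation}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if also $B\lesssim A$. The letter $\theta$ denotes a constant in $(0,1)$, which may be increased finitely many times. Fix
$$\max\left(\tfrac12,\,1-\tfrac1\ell\right)<\beta<1.$$
The $C^\beta(\T)$ norm is $|v|_\beta$, and the $\beta$-H\"older seminorm on an interval $J$ is $[v]_{\beta,J}$.

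Vector fields are identified with real functions, so $\phi^*v=(v\circ\phi)/\phi'$ and $\phi_*=(\phi^{-1})^*$. To \emph{rescale} a vector field on $J=[a,b]$ is to replace it by $x\mapsto v(a+|J|x)/|J|$. A diffeomorphism between intervals is rescaled by identifying both affinely with $[0,1]$.

Square brackets denote divided differences. In particular $v[J]=v[a,b]$ is the slope of $v$ across $J$. For a quadruple of distinct points, set
\begin{equation}\label{box}
\square v(a,b;c,d):=v[a,c]-v[a,d]-v[b,c]+v[b,d]=(a-b)(c-d)\,v[a,b,c,d].
\end{equation}
This vanishes when $v$ is a polynomial of degree at most two.

\subsection{Dynamical partitions}

Let $f$ be a critical circle map with irrational rotation number $[a_1,a_2,\dots]$. Reflecting the circle if necessary, we always assume $a_1\ge2$. Put $c_j:=f^j(0)$ for $j\in\mathbb Z$, and let $I_n$ be the closest-return interval bounded by $0$ and $c_{-q_n}$. The closed intervals
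$$f^{-k}(I_n),\quad 0\le k<q_{n+1},\qquad\text{and}\qquad f^{-k}(I_{n+1}),\quad 0\le k<q_n,$$
are the \emph{atoms} of a partition $\cP_n$ of the circle. We call the first kind \emph{long}.

The following is due to Yoccoz \cite{Yoc}, Herman and \Sw{} \cite{Swi}. Part (c) is Yoccoz's lemma on almost parabolic maps. See \cite{dFdM}, and \cite{dFG} for an account covering all real orders. The bounds are often stated for the forward orbit of $0$; the Koebe principle gives the backward form used here.

\begin{fact}\label{factReal}
The map $f$ is topologically conjugate to a rotation. As $f$ ranges over the maps with irrational rotation number in a bounded set, the following hold with uniform constants.
\begin{enumerate}
\item[(a)] Adjacent atoms of $\cP_n$ have comparable lengths.
\item[(b)] There is $c>0$ such that, for $0\le k<q_{n+1}$, $f^{-k}$ is a diffeomorphism of bounded distortion on the $c|I_n|$-neighbourhood $\hat I_n$ of $I_n$.
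\item[(c)] There is $n_0$ such that, for $n\ge n_0$ and $a=a_{n+2}$, the atoms of $\cP_{n+1}$ in $I_n$, numbered in order by $i=0,\dots,a$, have lengths comparable to $|I_n|\,(1+\min(i,a-i))^{-2}$. If $Sf<0$, this holds for all $n\ge-1$, where $I_{-1}$ is the circle cut at $0$.
\end{enumerate}
\end{fact}

For an atom $I=f^{-k}(I_n)$, put $\hat I:=f^{-k}(\hat I_n)$. We take $c$ small, so that $\hat I$ covers only a small part of each neighbour of $I$. Set
$$t_n:=|I_n\cup I_{n+1}|,\qquad B_n:=[-2t_n,2t_n].$$
By (a), $t_{n+1}\asymp t_n\asymp|I_n|$, and an atom of $\cP_{n+j}$ takes up a proportion $O(\theta^j)$ of the atom of $\cP_n$ containing it.

For $1\le k<q_{n+1}$, let $m(k)$ be the largest $m\le n$ with $f^{-k}(\hat I_n)\subset B_m$, or $0$ if there is none. The distance from $f^{-k}(\hat I_n)$ to $0$ is comparable to $t_{m(k)}$. The atoms of $\cP_n$ in $B_m$ have disjoint interiors and lengths $O(\theta^{n-m}t_m)$. Hence, increasing $\theta$,
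\begin{equation}\label{sum}
\sum_{k:\,m(k)=m}\left(\frac{|f^{-k}(I_n)|}{t_m}\right)^{1+\beta}\lesssim\theta^{n-m}.
\end{equation}

\begin{lem}\label{lemSmooth}
The rescaled maps $f^{-k}|_{\hat I_n}$, $0\le k<q_{n+1}$, are uniformly bounded in every $C^j$.
\end{lem}
\begin{proof}
The case $j=1$ is (b). We have
$$Sf^{-k}=-\sum_{i=1}^k(Sf\circ f^{-i})\,\big((f^{-i})'\big)^2$$
and $|D^jSf(x)|\lesssim|x|^{-2-j}$. By \eqref{sum}, a $C^j$ bound for all the rescaled maps $\phi$ gives a $C^{j-1}$ bound for their Schwarzians. Since $y=(\phi')^{-1/2}$ is comparable to $1$ and solves $y''=-\frac12(S\phi)y$, a $C^{j+2}$ bound follows.
\end{proof}

\subsection{Return maps and normalisation}\label{sReturn}

Put $g_n:=f^{q_n}-p_n$. The first return map to $I_n\cup I_{n+1}$ has two branches: $g_{n+1}$, with image $I_n$, and $g_n$, with image $I_{n+1}$. They meet at $c_{-q_n-q_{n+1}}$, which lies in $I_n$ at distance comparable to $t_n$ from $0$. Each branch is $f$ followed by a diffeomorphism whose inverse is covered by Lemma~\ref{lemSmooth}. The images of the two domains under $f$ are adjacent atoms, of lengths comparable to $t_n^\ell$.

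Glue the ends of $I_n\cup I_{n+1}$ by $g_n^{-1}\circ g_{n+1}$, which is a local diffeomorphism at $c_{-q_{n+1}}$. As $g_n$ and $g_{n+1}$ commute, the return map becomes a critical circle map $R_nf$ of order $\ell$. Orient the new circle from $I_{n+1}$ towards $I_n$ at $0$. Its rotation number is then
\begin{equation}\label{An}
A_n(\rho):=\frac{q_{n+1}\rho-p_{n+1}}{(q_{n+1}-q_n)\rho-(p_{n+1}-p_n)}=[1+a_{n+2},a_{n+3},\dots].
\end{equation}

Call $f$ \emph{normalised} if $f(x)=c_1+\sigma(x)$ on some interval $[-2\delta,2\delta]$. Since $c_1\neq0$, coordinates near $0$ and near $c_1$ can be chosen independently. So every critical circle map with irrational rotation number is $C^\infty$ conjugate to a normalised one.

\section{Loss of energy}\label{sEnergy}

On the line and on the circle respectively, put
$$E(w):=\iint_{\R^2}\frac{(w(x)-w(y))^2}{(x-y)^2}\,dx\,dy,\qquad
E_\T(w):=\iint_{\T^2}\frac{\pi^2(w(x)-w(y))^2}{\sin^2\pi(x-y)}\,dx\,dy.$$
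These are the squared $H^{1/2}$ seminorms. The \emph{energy} of $v\in H^{3/2}(\T)$ is $Q(v):=E_\T(v')$. The same letters denote the associated bilinear forms.

\begin{lem}\label{lemPower}
Let $u\in H^{3/2}(\R)$ have compact support, with $u(0)=0$. Then $v:=\sigma^*u$ belongs to $H^{3/2}(\R)$ and
$$E(v')+(\ell-1)\,E(v/x)\le E(u').$$
\end{lem}
\begin{proof}
The only elements of $H^{-3/2}$ supported at $0$ are multiples of the Dirac mass. So $u$ is a limit in $H^{3/2}$ of elements of $C_c^\infty(\R\setminus\{0\})$. Also $v$ is continuous at $0$, since $u\in C^\beta$ and $\beta\ell>\ell-1$. By Fatou's lemma we may therefore assume $u\in C_c^\infty(\R\setminus\{0\})$.

Up to a constant, $E(w)$ is the Dirichlet integral of the harmonic extension of $w$ to the upper half-plane. The logarithm takes the half-plane to a strip of height $\pi$. Let $\hat w_+,\hat w_-$ be the Fourier transforms of $s\mapsto w(e^s)\pm w(-e^s)$. Separating variables in the strip gives
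$$E(w)=\mathrm{const}\sum_\pm\int_0^\infty k\,\omega_\pm(k)\,|\hat w_\pm(k)|^2\,dk,$$
where $\omega_+(k)=\tanh\frac{\pi k}2$ and $\omega_-(k)=\coth\frac{\pi k}2$.

Let $U=u/x$ and $V=v/x$. In the variable $s$ we have $u'=U+\partial_sU$ and $v'=V+\partial_sV$, while $V(\pm e^s)=U(\pm e^{\ell s})/\ell$. Thus $\hat U_\pm(k/\ell)=\ell^2\hat V_\pm(k)$. Consequently $E(v/x)$, $E(v')$ and $E(u')$ are obtained by integrating $k|\hat V_\pm(k)|^2$ against
$$\omega_\pm(k),\qquad(1+k^2)\,\omega_\pm(k),\qquad(\ell^2+k^2)\,\omega_\pm(k/\ell)$$
respectively. It remains to check that, for $k>0$,
\begin{equation}\label{mult}
(\ell^2+k^2)\,\omega_\pm(k/\ell)\ge(\ell+k^2)\,\omega_\pm(k).
\end{equation}
For $\omega_-$ this is clear, as $\coth$ decreases. The function $(1+y^{-2})^{1/2}\omega_+(y)$ also decreases, since its logarithmic derivative is
$$\frac\pi{\sinh\pi y}-\frac1{y(1+y^2)}$$
and $\sinh\pi y\ge\pi y(1+y^2)$. Comparing its values at $k/\ell$ and $k$,
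$$(\ell^2+k^2)\,\omega_+(k/\ell)\ge\sqrt{(\ell^2+k^2)(1+k^2)}\;\omega_+(k).$$
The Cauchy--Schwarz inequality now gives \eqref{mult}.
\end{proof}

Smooth changes of coordinate affect the energy only at lower order.

\begin{lem}\label{lemDiffeo}
If $\phi$ is an increasing $C^\infty$ diffeomorphism of $\T$, then
$$|Q(\phi^*u)-Q(u)|\lesssim\|u\|_{H^{1/2}}^2 .$$
\end{lem}
\begin{proof}
Let $v=\phi^*u$ and $b=\phi''/\phi'$, so that $w:=u'\circ\phi=v'+bv$. The function
$$\Lambda(x,y)=\log\frac{\sin\pi(\phi(x)-\phi(y))}{\sin\pi(x-y)}$$
is smooth on $\T^2$. Changing variables,
$$Q(u)-E_\T(w)=\iint(w(x)-w(y))^2\,\partial_x\partial_y\Lambda=-2\iint w(x)w(y)\,\partial_x\partial_y\Lambda .$$
Integration by parts shows this to be $O(\|v\|_{L^2}^2)$. Next,
$$E_\T(w)=Q(v)+2E_\T(v',bv)+E_\T(bv),$$
and the last term is $O(\|v\|^2_{H^{1/2}})$. Expand the middle term in Fourier series and symmetrise. It is bounded by a constant times
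$$\sum_{j,k}\big|\,k|k|-j|j|\,\big|\;|\hat b(k-j)|\,|\hat v(j)|\,|\hat v(k)|.$$
The first factor is $O\big((1+|k-j|)^2(1+|j|)^{1/2}(1+|k|)^{1/2}\big)$ and $\hat b$ decays rapidly. So this too is $O(\|v\|^2_{H^{1/2}})$. Finally, $\|v\|_{H^{1/2}}\asymp\|u\|_{H^{1/2}}$.
\end{proof}

We record two consequences of integration by parts and of the identity $\pi^2/\sin^2\pi x=\sum_n(x+n)^{-2}$. If $u,v$ are supported in a common arc of length $\frac12$, then
\begin{equation}\label{local}
Q(u,v)=E(u',v')+O(\|u\|_\infty\|v\|_\infty).
\end{equation}
If they have disjoint supports, then
\begin{equation}\label{far}
|Q(u,v)|\lesssim\iint\frac{|u(x)|\,|v(y)|}{\mathrm{dist}(x,y)^4}\,dx\,dy.
\end{equation}

For a normalised map $f$, with $\delta$ small, define
$$Tu:=f^*\big(u-u(c_1)\big).$$

\begin{prop}\label{propLoss}
If $u\in H^{3/2}(\T)$, then $Tu\in H^{3/2}(\T)$ and $Tu(0)=0$. With $V(x):=Tu(x)/x$,
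$$Q(Tu)+(\ell-1)\iint_{[-\delta,\delta]^2}\frac{(V(x)-V(y))^2}{(x-y)^2}\,dx\,dy\le Q(u)+C|u|_\beta^2 .$$
For given $\delta$, the constant $C$ is uniform on bounded sets of maps.
\end{prop}
\begin{proof}
Use a smooth partition of unity to write $u-u(c_1)=u_0+u_1+u_2$, with supports in the images under $f$ of
$$\{|x|\le\delta/2\},\qquad\{\delta/4\le|x|\le2\delta\},\qquad\{|x|\ge\delta\}.$$
Then
$$Q(u)=Q(u_0+u_1)+2Q(u_0,u_2)+Q(2u_1+u_2,u_2),$$
and $Q(Tu)$ has the same expansion in the $f^*u_i$. Since $\beta\ell>\ell-1$, each $f^*u_i$ is $O(|u|_\beta)$ and vanishes at $0$.

Compare the first terms by \eqref{local} and Lemma~\ref{lemPower}; this produces the double integral. Both second terms are $O(|u|_\beta^2)$ by \eqref{far}. In the third term, $f$ may be replaced by a smooth diffeomorphism. Lemma~\ref{lemDiffeo}, polarised, then applies, and $C^\beta\subset H^{1/2}$.
\end{proof}

\section{The linearised equation}\label{sLin}

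Let $f_0,f_1$ be normalised maps of order $\ell$ with the same irrational rotation number $\rho$. Let $X\in C^\infty(\T)$ be constant near $0$. Choose $\delta$ which works for both maps and such that $X$ is constant on $[-2\delta,2\delta]$. The maps
\begin{equation}\label{path}
f=(1-s)f_0+sf_1+t,\qquad s\in[0,1],\ t\in\R,
\end{equation}
are normalised and form a bounded set.

\begin{prop}\label{propLin}
There are $C>0$ and $\theta<1$ with the following property. For each map \eqref{path} with rotation number $\rho$, there exist $\tau\in\R$ and a $C$-Lipschitz vector field $v$ such that
$$v\circ f-f'v=X+\tau,\qquad v(0)=0,$$
and $|v[I]-v[J]|\le C\theta^n$ whenever $I\in\cP_n$ meets $J\in\cP_n\cup\cP_{n+1}$.
\end{prop}

We first solve a damped equation, whose solutions have finite energy. The loss of energy at the critical point then bounds the non-linearity of a solution, summed over all scales below $t_n$, by its non-linearity around scale $t_n$. The dynamics spreads information from the critical point to the rest of the circle. Together these force exponential decay, uniformly in the damping.

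Take $n_0\ge2$ as in Fact~\ref{factReal}, large enough that $B_{n_0}\subset[-\delta,\delta]$ for all the maps \eqref{path} with irrational rotation number. Let $\cK$ be the set of those whose first $n_0+1$ partial quotients agree with those of $\rho$. Their atoms of level $n_0$ have lengths comparable to $1$. Unless stated otherwise, constants in this section are uniform in $f\in\cK$ and in $r$.

\subsection{Damping}

For $0<r\le1$, consider the equation
\begin{equation}\label{damped}
r\,v\circ f-f'v=X+\tau,\qquad v(0)=0,
\end{equation}
with unknowns $v$ and $\tau\in\R$.

\begin{lem}\label{lemUnique}
If $X=0$, the only continuous solution of \eqref{damped} is $v=0$.
\end{lem}
\begin{proof}
We may assume $\tau\ge0$. By induction, $v(c_j)\ge\tau$ for $j\ge1$. The $c_j$ accumulate at $0$, so $\tau=0$. Then $v$ vanishes at all the $c_j$, $j\geq 0$, which are dense.
\end{proof}

\begin{lem}\label{lemExist}
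For $r<1$, equation \eqref{damped} has a solution in $H^{3/2}(\T)$.
\end{lem}
\begin{proof}
Let $\cH=\{v\in H^{3/2}(\T):v(0)=0\}$, with norm $Q^{1/2}$. The equation reads $(1-rT)v=(X(0)-X)/f'$, and the right-hand side lies in $\cH$. By Proposition~\ref{propLoss}, $T$ is bounded on $\cH$ and
$$(1-r)\|v\|\le\|(1-rT)v\|+C|v|_\beta.$$
As $\cH$ embeds compactly in $C^\beta$, the operator $1-rT$ is semi-Fredholm for $0\le r<1$. Its index is constant, hence zero. It is injective by Lemma~\ref{lemUnique}, hence invertible.
\end{proof}

Let $v\in C^\beta$ solve \eqref{damped}. Put $N:=|v|_\beta+\|X\|_{C^3}$ and $V(x):=v(x)/x$. For $n\ge n_0$, we measure the non-linearity of $v$ on $B_n$ in two ways:
$$z_n:=t_n^{\beta-1}\min_{\alpha\in\R}\,[v-\alpha x]_{\beta,B_n},\qquad
e_n^2:=t_n^{-2}\iint_{B_n^2}(V(x)-V(y))^2\,dx\,dy .$$
For $n<n_0$ set $z_n=e_n=N$. Since $\beta>\frac12$, we have $e_n\lesssim z_n$. Also $z_{n+1}\lesssim z_n$. Let
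$$Z_n:=\sum_{m\ge0}\theta^{|n-m|}z_m .$$
We write $u_n:=v-\alpha x$ on $B_n$, for the minimising $\alpha$. Thus $|u_n|\lesssim z_nt_n$.

\subsection{Transport along orbits}

\begin{lem}\label{lemTransfer}
Let $n\ge n_0$ and $0\le k<q_{n+1}$. For any quadruple $\xi$ in an interval $J\subset\hat I_n$,
$$\big|\square v(f^{-k}\xi)-r^k\,\square v(\xi)\big|\lesssim Z_n\left(|J|/t_n\right)^{1+\beta}.$$
\end{lem}
\begin{proof}
For a diffeomorphism $\phi$, put $\Lambda(x,y)=\log\phi[x,y]$. If $\tilde w\circ\phi-\phi'w=Y$, direct computation gives
\begin{equation}\label{identity}
\tilde w[\phi(x),\phi(y)]-w[x,y]=w(x)\,\partial_x\Lambda+w(y)\,\partial_y\Lambda+\frac{Y[x,y]}{\phi[x,y]} .
\end{equation}
Take $\phi=f$, $w=v$ and $\tilde w=rv$ on $J_j:=f^{-j}(J)$, where $1\le j\le k$. Let $m=m(j)$. On $J_j^2$, the derivatives of $\Lambda$ of order $i\geq1$ are $O(t_m^{-i})$. We form the alternating sum \eqref{box} of the right-hand side of \eqref{identity}.

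Suppose $m\ge n_0$. Then the last term vanishes. By homogeneity, $x\partial_x\Lambda+y\partial_y\Lambda=\ell-1$, so replacing $v$ by $u_m$ changes the right-hand side only by a constant. The alternating sum is therefore at most a constant times
$$|J_j|\left(t_m^{-2}\mathop{\mathrm{osc}}_{J_j}u_m+t_m^{-3}|J_j|\sup_{J_j}|u_m|\right)\lesssim z_m\left(|J_j|/t_m\right)^{1+\beta}.$$
If $m<n_0$, then $t_m\asymp1$ and the same bound holds with $z_m=N$.

Hence $\square v(f^{-j}\xi)-r\,\square v(f^{1-j}\xi)=O\big(z_m(|J_j|/t_m)^{1+\beta}\big)$. Now use $|J_j|\asymp|f^{-j}(I_n)|\,|J|/t_n$ and sum over $j$ by \eqref{sum}.
\end{proof}

The branches of the return map correspond to the two pairs
\begin{equation}\label{pairs}
(m,q)=(n,q_{n+1})\qquad\text{and}\qquad(m,q)=(n+1,q_n).
\end{equation}
For each of them put $G:=f^{q-1}$ and $K:=G^{-1}(\hat I_m)$. Then $K\subset f(B_n)$ and $|K|\asymp t_n^\ell$. On $K$, define
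$$W:=r^q\,G^*u_n-f_*u_n .$$
The roughness of the two terms cancels.

\begin{lem}\label{lemW}
For $n\geq n_0$, the rescaled $C^{2+\beta}$ norm of $W$ on $K$ is $O(Z_n)$.
\end{lem}
\begin{proof}
The rescaled supremum of $W$ is $O(z_n)$. By \eqref{damped} and the form of $f$ on $B_n$, the field $f_*u_n$ differs from $rv$ by an affine function. So
$$\square W=r\left(r^{q-1}\,\square(G^*u_n)-\square v\right).$$
Let $\xi\subset K$ be a quadruple of diameter $h|K|$. Apply \eqref{identity} with $\phi=G$, $\tilde w=u_n$, $w=G^*u_n$ and $Y=0$. With Lemma~\ref{lemSmooth}, the estimate in the previous proof gives
$$\square(G^*u_n)(\xi)=\square v(G\xi)+O(z_nh^{1+\beta}).$$
By Lemma~\ref{lemTransfer}, $\square W(\xi)=O(Z_nh^{1+\beta})$. Taking $\xi$ equally spaced, we see that the third differences of the rescaled field, with step $h$, are $O(Z_nh^{2+\beta})$. Together with the supremum, this bounds the $C^{2+\beta}$ norm, by the usual description of H\"older spaces through finite differences.
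\end{proof}

\subsection{Small scales at the critical point}

\begin{lem}\label{lemTail}
If $v\in H^{3/2}(\T)$ solves \eqref{damped}, then for all $n$,
\begin{equation}\label{tail}
\sum_{j\ge n}e_j^2\lesssim Z_n^2 .
\end{equation}
\end{lem}
\begin{proof}
It suffices to treat $n\ge n_0$. Say $I_n$ lies to the right of $0$. Let $H:\R\to[0,1]$ be a smooth step at scale $t_n$, equal to $0$ on $(-\infty,-c't_n]$ and to $1$ on $[c't_n,\infty)$, for a small constant $c'$. Put
$$\chi_n:=H-H\circ g_n,\qquad\chi_{n+1}:=H\circ g_{n+1}-H.$$
Each $\chi_m$ is supported in $\hat I_m$, and its $j$th derivative is $O(t_n^{-j})$ by Lemma~\ref{lemSmooth}. We view it as a function on $\T$. Because $g_n$ and $g_{n+1}$ commute,
\begin{equation}\label{unity}
\chi_n+\chi_{n+1}=\chi_n\circ f^{q_{n+1}}+\chi_{n+1}\circ f^{q_n}.
\end{equation}
Summing over the two pairs \eqref{pairs}, define
$$d:=\sum_{(m,q)}\ \sum_{k=0}^{q-1}r^k\,(f^k)^*(\chi_mu_n)\in H^{3/2}(\T).$$
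On a neighbourhood of $0$ of size comparable to $t_n$, we have $d=u_n$. The sum for $S:=rd-f_*d$ telescopes, and \eqref{unity} gives
$$S=\sum_{(m,q)}\big(r^qG^*(\chi_mu_n)-f_*(\chi_mu_n)\big)=\sum_{(m,q)}(\chi_m\circ G)\,W .$$
So $S$ is supported in $f(B_n)$, an interval around $c_1$ of length $l\asymp t_n^\ell$. By Lemma~\ref{lemW}, its rescaled $C^{2+\beta}$ norm is $O(Z_n)$.

The terms of $d$ correspond to the atoms $I\in\cP_n$. Each is supported in $\hat I$ and has rescaled $C^\beta$ norm $O(z_n)$, and the supports have bounded overlap. By Fact~\ref{factReal}(a), $|I|\lesssim l+|y-c_1|$ for $y\in\hat I$. Therefore
$$|d|_\beta\lesssim z_n,\qquad|d(y)|\lesssim z_n\,(l+|y-c_1|),$$
and on the $3l$-neighbourhood of $c_1$ the rescaled $C^\beta$ norm of $d$ is $O(z_n)$.

With a cut-off at scale $l$, split $d$ into a part supported in that neighbourhood and a part vanishing within $2l$ of $c_1$. For the first part use \eqref{local}. The form $E(u',w')$ is invariant under rescaling and is bounded by a constant times $\|u\|_{H^{1/2}}\|w\|_{H^{5/2}}$; these norms are controlled because $\beta>\frac12$. For the second part use \eqref{far}. We find
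$$|Q(d,S)|+Q(S)+|rd-S|_\beta^2\lesssim Z_n^2 .$$

Now $rd-S=f_*d$ vanishes at $c_1$, so $d=T(rd-S)$. Proposition~\ref{propLoss} gives, for some constant $c''>0$,
$$Q(d)+(\ell-1)\iint_{|x|,|y|\le c''t_n}\frac{(V(x)-V(y))^2}{(x-y)^2}\,dx\,dy\le r^2Q(d)+CZ_n^2 .$$
Since $Q(d)$ is finite, the double integral is $O(Z_n^2)$. The sum of $t_j^{-2}$ over those $j$ with $x,y\in B_j$ is $O(|x-y|^{-2})$. So the integral bounds $\sum e_j^2$ over all $j$ with $2t_j\le c''t_n$. The remaining $j\ge n$ are bounded in number, and for them $e_j\lesssim z_n$.
\end{proof}

\subsection{Slopes}

In this subsection we assume that either $r=1$, or $f$ has bounded type. In the second case only, constants may depend on the bound on the partial quotients, though not on $r$.

\begin{lem}\label{lemFunnel}
If $n\ge n_0$ and $J\subset I_n$ is an atom of $\cP_{n+1}$, then $|u_n[J]|\lesssim Z_n$.
\end{lem}
\begin{proof}
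We have $|u_n[J]|\lesssim z_nt_n/|J|$. This suffices if $J=I_{n+2}$ or if $a=a_{n+2}$ is bounded. So assume that $r=1$ and that $a$ is large. Rescale $I_n$ to $[0,1]$, keeping $0$ fixed, and write $u=u_n$, $g=g_{n+1}$, $Z=Z_n$.

Let $x_0<\dots<x_a$ be the non-zero endpoints of the atoms, so that $g(x_i)=x_{i+1}$. With $\nu_i:=1+\min(i,a-i)$, Fact~\ref{factReal}(c) gives $x_{i+1}-x_i\asymp\nu_i^{-2}$. On $M:=[x_0,x_{a-1}]$, the map $g$ is bounded in $C^3$ and $g'\asymp1$. The usual distortion estimate gives
$$D_i:=(g^i)'(x_0)\asymp\nu_i^{-2}.$$
The function $R:=u\circ g-g'u$ is the rescaling of $(G'W)\circ f$. So $\|R\|_{C^2(M)}\lesssim Z$ by Lemma~\ref{lemW}.

On $[x_i,x_{i+1}]$ we have $g(x)-x\asymp\nu_i^{-2}$. The minimum of $g(x)-x$ on $M$ is thus attained at an interior point $b$, in an atom with $\nu_i\asymp a$. It follows that $g'(b)=1$ and that $|x_i-b|\lesssim\nu_i^{-1}$ for all $i$. Taylor's formula gives
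$$\nu_i^{-2}\lesssim a^{-2}+g''(b)\,\nu_i^{-2}+\nu_i^{-3}.$$
Taking $i$ to be a large constant, we obtain $g''(b)\gtrsim1$.

Subtracting a constant $A$ from $u$ adds $A(g'-1)$ to $R$. With a suitable $A=O(Z)$, we may therefore assume $R'(b)=0$. Then $R(x_i)=R(b)+O(Z\nu_i^{-2})$. Now
\begin{equation}\label{telescope}
\frac{u(x_{i+1})}{D_{i+1}}-\frac{u(x_i)}{D_i}=\frac{R(x_i)}{D_{i+1}} .
\end{equation}
Summing over all $i$ gives $a^3|R(b)|\lesssim aZ$. Hence $|R(x_i)|\lesssim Z\nu_i^{-2}$, and every term in \eqref{telescope} on the right is $O(Z)$. Summing from the nearer end gives $|u(x_i)|\lesssim Z\nu_i^{-1}$. Finally,
$$u(x_{i+1})-u(x_i)=(g'(x_i)-1)\,u(x_i)+R(x_i)=O(Z\nu_i^{-2}).\qedhere$$
\end{proof}

\begin{lem}\label{lemSlopes}
If $n\ge n_0$ and $I\in\cP_n$ meets $J\in\cP_n\cup\cP_{n+1}$, then $|v[I]-v[J]|\lesssim Z_n$.
\end{lem}
\begin{proof}
Let $f^k$ map $I$ onto $I_n$ or $I_{n+1}$, as in the definition of $\cP_n$. Write $\hat I=[a,b]$, let $c$ be its midpoint, and let $P_I$ be the quadratic polynomial which agrees with $v$ at $a,b,c$. For $x\in\hat I$, \eqref{box} gives
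$$|v(x)-P_I(x)|=\frac{|x-a|\,|x-b|}{b-a}\,|\square v(a,b;c,x)|.$$
Transfer the quadruple to $B_n$ by Lemma~\ref{lemTransfer}. There $\square v=\square u_n$ and $|u_n|\lesssim z_nt_n$. This yields
$$|\square v(a,b;c,x)|\lesssim Z_n|I|/\min(x-a,b-x),$$
so
\begin{equation}\label{quad}
|v-P_I|\lesssim Z_n|I|
\end{equation}
on $\hat I$. If $I'$ is adjacent to $I$, then $|\hat I\cap\hat I'|\asymp|I|$. Comparing $P_I$ with $P_{I'}$ there extends \eqref{quad} to $I'$.

Next let $J=[x,y]\subset I$ be an atom of $\cP_{n+1}$. Apply Lemma~\ref{lemTransfer} to the quadruple $(x,a;y,b)$, subtracting $P_I$ from $v$ on $\hat I$ and $\alpha x$ from $v$ on $B_n$. On each side, three of the four slopes are taken across a definite fraction of the interval, so they are $O(Z_n)$. With Lemma~\ref{lemFunnel}, we get
\begin{equation}\label{child}
|(v-P_I)[J]|\lesssim Z_n+|u_n[f^k(J)]|\lesssim Z_n .
\end{equation}

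By \eqref{quad} and \eqref{child}, it remains to show that $|I|\,|P_I''|\lesssim Z_n$. For $J$ as in \eqref{child}, we claim that
$$|P_J''-P_I''|\lesssim Z_n/|J|.$$
If $J=I$, the polynomials coincide. Otherwise $J$ has a neighbour $J'\subset I$ in $\cP_{n+1}$. Consider the second divided difference of $v$ at the three endpoints of $J$ and $J'$. Up to $O(Z_n/|J|)$, it equals $P_I''/2$ by \eqref{child}, and $P_J''/2$ by \eqref{quad} at level $n+1$. This proves the claim.

At level $n_0$, $P_I''=O(N)$. Summing the claim over the ancestors $I^{(m)}\in\cP_m$ of $I$, and using $|I|/|I^{(m)}|\lesssim\theta^{n-m}$, we get
$$|I|\,|P_I''|\lesssim\sum_{m\le n}\theta^{n-m}Z_m.$$
After increasing $\theta$, this is $O(Z_n)$.
\end{proof}

\begin{lem}\label{lemDecay}
Suppose $(z_n)$ is bounded and \eqref{tail} holds. Then
\begin{equation}\label{apriori}
\Lip(v)\lesssim N\qquad\text{and}\qquad|v[I]-v[J]|\lesssim\theta^nN
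\end{equation}
whenever $I\in\cP_n$ meets $J\in\cP_n\cup\cP_{n+1}$.
\end{lem}
\begin{proof}
Let $v_m$ be the piecewise-linear interpolant of $v$ on $\cP_m$. Let $n$ exceed $n_0$ by a suitable constant, so that $B_n$ lies in two adjacent atoms of level $n-O(1)\geq n_0$. By Lemma~\ref{lemSlopes}, the slopes of $v_n$ on $B_n$ differ by $O(Z_n)$. For $m\ge n$, the function $v_{m+1}-v_m$ has Lipschitz constant $O(Z_m)$, and on $B_n$ it is $O(Z_m\theta^{m-n}t_n)$. Fix $\beta'\in(\beta,1)$. Summing over $m$ and increasing $\theta$,
$$t_n^{\beta'-1}\min_\alpha\,[v-\alpha x]_{\beta',B_n}\lesssim Z_n .$$

Consider functions on $[-2,2]$ vanishing at $0$, modulo linear ones. There $C^{\beta'}$ embeds compactly in $C^\beta$, and the expression defining $e_n$ is a weaker norm. So for every $\eps>0$ there is $C_\eps$ with
$$z_n\le\eps Z_n+C_\eps e_n .$$
For the finitely many smaller $n$ we have $z_n\lesssim N=e_0$. As $(z_n)$ is bounded, we may take $\eps$ small and iterate this inequality. With a larger $\theta$, it gives
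\begin{equation}\label{ze}
Z_n\lesssim\sum_m\theta^{|n-m|}e_m .
\end{equation}

By \eqref{tail} and the Cauchy--Schwarz inequality, $\sum e_m^2$ is finite and
$$\sum_{m\ge n}e_m^2\lesssim\sum_m\theta^{|n-m|}e_m^2\qquad(n\ge0).$$
Let $1<\lambda<\theta^{-1/2}$. Multiply by $\lambda^n$ and sum over $0\le n\le M$. With $m'=\min(m,M)$, we get
$$\sum_m(1+\lambda+\dots+\lambda^{m'})\,e_m^2\le C'\sum_m\lambda^{m'}e_m^2,$$
where $C'$ is independent of $\lambda$ and $M$. Choose $\lambda$ close to $1$, and then $m_0$, so that $1+\dots+\lambda^j\ge2C'\lambda^j$ for $j\ge m_0$. For $M\ge m_0$ this leaves
$$\sum_{m\ge m_0}\lambda^{m'}e_m^2\le\sum_{m<m_0}\lambda^me_m^2\lesssim N^2 .$$
Thus $e_m\lesssim\lambda^{-m/2}N$. By \eqref{ze} and Lemma~\ref{lemSlopes}, the differences of slopes decay exponentially. Slopes at levels up to $n_0$ are $O(N)$, so all slopes are $O(N)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propLin}]
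We use the following observation three times. Let $f_i\to f$ in $\cK$ and $r_i\to1$. Let $v_i$ be corresponding solutions of \eqref{damped} which satisfy \eqref{apriori} with fixed constants. Then $|v_i|_\beta$ is bounded. Otherwise a subsequence of $v_i/|v_i|_\beta$ would be uniformly Lipschitz and would converge in $C^\beta$ to a non-zero solution with $X=0$, contradicting Lemma~\ref{lemUnique}.

First let $f\in\cK$ have bounded type. For $r<1$, Lemma~\ref{lemExist} gives a solution $v^r\in H^{3/2}$. By the Sobolev inequality and scale invariance, its $z_n$ are $O(Q(v^r)^{1/2})$. Lemmas~\ref{lemTail} and~\ref{lemDecay} give \eqref{apriori}, with constants independent of $r$. So the $v^r$ are uniformly Lipschitz along a sequence $r\to1$, and a subsequence converges in $C^\beta$ to a Lipschitz solution $v$ with $r=1$.

The constants in \eqref{tail} do not depend on the partial quotients. That inequality passes to $v$, by Fatou's lemma on the left and dominated convergence on the right. Apply Lemma~\ref{lemDecay} again, now in the case $r=1$. We find that $v$ satisfies \eqref{apriori} with constants uniform on $\cK$.

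Next let $f$ have rotation number $\rho$. Approximate it by translates of bounded type. By the observation, a subsequence of their solutions converges to a solution for $f$, which again satisfies \eqref{apriori}.

Finally, the maps \eqref{path} with rotation number $\rho$ form a compact subset of $\cK$. The observation shows that $N$ is bounded on it.
\end{proof}

\section{Proofs of Theorems \ref{thmRig} and \ref{thmPar}}\label{sProofs}

Write $Lw:=w\circ f-f'w$. A \emph{perturbation} of $f$ with \emph{velocity} $Y\in C(\T)$ is a family of circle homeomorphisms with $f_\eps=f+\eps Y+o(\eps)$ uniformly. Recall that, at an irrational rotation number, strictly increasing a lift strictly increases the rotation number.

\begin{lem}\label{lemCompare}
If $w$ is continuous and $a<Y-Lw<b$, then $\rho(f_\eps)$ lies between $\rho(f+a\eps)$ and $\rho(f+b\eps)$ for small $|\eps|$.
\end{lem}
\begin{proof}
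We may take $w$ smooth. With $k_\eps=\mathrm{id}+\eps w$, we have
$$k_\eps^{-1}\circ f_\eps\circ k_\eps=f+\eps(Y-Lw)+o(\eps).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmRig}]
Normalise the two maps and call them $f_0,f_1$. Let $X=f_1-f_0$. There is a unique $t(s)$ for which $f_s:=f_0+sX+t(s)$ has the given rotation number. By monotonicity, $t$ is $\|X\|_\infty$-Lipschitz. Let $v_s,\tau_s$ be given by Proposition~\ref{propLin}. Wherever $t'(s)$ exists, Lemma~\ref{lemCompare} forces $t'(s)=\tau_s$, for the rotation number is constant.

At such $s$, the sequences $\frac d{ds}f_s^j(0)$ and $v_s(f_s^j(0))$ start from $0$ and obey the same recursion, so they agree. Let $h_s$ be the conjugacy from $f_0$ to $f_s$ fixing $0$. Then
$$h_s(x)=x+\int_0^sv_{s'}(h_{s'}(x))\,ds'$$
on the critical orbit, and by density everywhere. For $h=h_1$ and every atom $I$ it follows that
$$\log\frac{|h(I)|}{|I|}=\int_0^1v_s[h_s(I)]\,ds .$$
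By Proposition~\ref{propLin}, the step functions taking these values on the atoms of $\cP_n$ converge uniformly. Their limit oscillates by $O(\theta^n)$ on any two adjacent atoms of $\cP_n$. It is therefore continuous, and equals $\log h'$.

By Fact~\ref{factReal}, $t_n\gtrsim C^{-n}$ and all atoms of $\cP_n$ have length $\gtrsim C^{-n}q_{n+1}^{-2}$, for some $C$. These give the two H\"older statements.
\end{proof}

\begin{lem}\label{lemMeasure}
Let $f$ be normalised, with irrational rotation number. There is a probability measure $\mu$ such that $\mu(Lw)=0$ for all bounded Borel functions $w$, and such that for each $Y\in C(\T)$,
$$\inf_{w\in C(\T)}\|Y-\mu(Y)-Lw\|_\infty=0.$$
\end{lem}
\begin{proof}
By Lemma~\ref{lemCompare} with $f_\eps=f$, the function $Lw$ has a zero whenever $w$ is continuous. If $X$ is smooth and constant near $0$, Proposition~\ref{propLin} with $f_0=f_1=f$ gives $X=Lv+\mu(X)$ for some constant $\mu(X)$. This constant is therefore unique, linear in $X$, and lies between $\min X$ and $\max X$.

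Such $X$ are dense in $C(\T)$. So $\mu$ extends to a probability measure with the approximation property. Since each $Lw$ has a zero, this property gives $\mu(Lw)=0$ for continuous $w$. That says $f_*\mu=f'\mu$, an identity of measures, which we may test on Borel functions.
\end{proof}

Call a perturbation \emph{transverse} if $Y-Lw$ has no zero for some continuous $w$. This is invariant under $C^1$ conjugacy. For normalised $f$, it means that $\mu(Y)\neq0$.

\begin{prop}\label{propKappa}
Let $f_\eps$ and $\tilde f_\eps$ be transverse perturbations of critical circle maps with the same order and the same irrational rotation number. There is $\kappa\ne0$ such that, if $\eps,\eps'\to0$ with $\rho(f_\eps)=\rho(\tilde f_{\eps'})\notin\mathbb Q$, then $\eps'=(\kappa+o(1))\eps$.
\end{prop}
\begin{proof}
By Theorem~\ref{thmRig}, we may assume that both are perturbations of one normalised map $f$, with velocities $Y$ and $\tilde Y$. Let $\eta$ be the unique number for which $\rho(f+\eta)$ is the common irrational value. By Lemmas~\ref{lemCompare} and~\ref{lemMeasure},
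$$\eta=(\mu(Y)+o(1))\,\eps=(\mu(\tilde Y)+o(1))\,\eps' .\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmPar}]
Let $t_0\in\cI$. Both families have positive velocity, so are transverse. Proposition~\ref{propKappa} gives
$$\Phi(t)-\Phi(t_0)=(\kappa+o(1))(t-t_0)$$
as $t\to t_0$ in $\cI$, and $\kappa>0$ because $\Phi$ increases. The estimate extends to the endpoints of steps by continuity, and to the steps themselves by linearity.
\end{proof}

\section{Parameter space}\label{sPar}

\subsection{The width of steps}

Fix a family of order $\ell$. The reflected maps $x\mapsto1-f_{1-t}(-x)$ also form a family, so it suffices to study heights in $[0,\frac12]$.

The \emph{centre} of the step of height $p/q$ is the unique $t$ with $f_t^q(0)=p$. To a word $w=(a_1,\dots,a_{n+1})$ with $a_1\ge2$, associate the interval $J_w$ between the centres of
\begin{equation}\label{ends}
\frac{p_{n+1}}{q_{n+1}}\qquad\text{and}\qquad\frac{p_n+p_{n+1}}{q_n+q_{n+1}} .
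\end{equation}
A parameter $t\in\cI$ lies in $J_w$ exactly when the expansion of $\rho(f_t)$ begins with $w$. The intervals $J_{wa}$, $a\geq1$, lie in $J_w$ and have disjoint interiors. Expansion in phase space will be measured by
$$\Sigma_n(f):=\sum_{I\in\cP_n}\frac1{|I|} .$$
By Fact~\ref{factReal}(a), the long atoms contribute a definite proportion of this sum.

\begin{lem}\label{lemCatch}
If $t\in\cI\cap J_w$, then its distance to each endpoint of $J_w$ is comparable to $1/\Sigma_n(f_t)$.
\end{lem}
\begin{proof}
Write $f=f_t$. Let $p/q$ be one of the fractions \eqref{ends}, let $t'$ be its centre, and put $y_j:=f_{t'}^j(0)$. The points $\zeta_j:=f^{-j}(y_j)$, $0\le j\le q$, move monotonically across the interval $K$ bounded by $0$ and $f^{-q}(p)$. The image of $[\zeta_{j-1},\zeta_j]$ under $f^j$ has length
$$|f_{t'}(y_{j-1})-f(y_{j-1})|\asymp|t'-t|.$$
Put $K_j:=f^j(K)$. Provided the maps $f^{j-1}:K_1\to K_j$ have bounded distortion, we obtain
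$$1=\sum_{j=1}^q\frac{|f([\zeta_{j-1},\zeta_j])|}{|K_1|}\asymp|t'-t|\sum_{j=1}^q\frac1{|K_j|} .$$

In both cases $|K|\asymp t_n$, and $K$ lies in the domain of the branch $g_{n+1}$ of the return map. So $K_1,\dots,K_{q_{n+1}}$ lie in the long atoms of $\cP_n$, one in each, with comparable lengths and bounded distortion. This settles $q=q_{n+1}$, and shows that $|c_{q_{n+1}}|\asymp t_n$.

If $q=q_n+q_{n+1}$, then $K_{q_{n+1}}$ is the part of $I_n$ beyond $c_{q_{n+1}}$, so $f$ has bounded distortion on it. For $n=0$ this is the last iterate. For $n\geq1$, the remaining $q_n$ images lie in the long atoms of $\cP_{n-1}$, again with comparable lengths and bounded distortion. They contribute $O(\Sigma_{n-1})=O(\Sigma_n)$.
\end{proof}

Thus $|J_w|\asymp1/\Sigma_n(f_t)$, and the step of height $p_{n+1}/q_{n+1}$ covers a definite proportion of $J_w$. In particular, for some $c>0$,
\begin{equation}\label{porous}
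\sum_{a\ge1}|J_{wa}|\le(1-c)|J_w| ,
\end{equation}
so $\cI$ has measure zero. Each rational in $(0,\frac12)$ has two expansions $w,w'$, one for each side of the centre. Its step $\Delta$ satisfies
\begin{equation}\label{width}
|\Delta|\asymp|J_w|+|J_{w'}| .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{corShe}]
Let $\rho(f_{t_0})=\rho$, and choose $n$ beyond which the expansion is periodic. The construction of \S\ref{sReturn} applies to $f_{t_0+\eps}$ for small $\eps$, with the same $p_i$ and $q_i$. The resulting map has rotation number $A_n(\rho(f_{t_0+\eps}))$.

The gluing map is $C^1$ in $(\eps,x)$. So we can identify the glued circles with $\T$ by charts $\pi_\eps$ which are $C^1$ in $(\eps,x)$, with $\pi_0$ smooth and normalising $R_nf_{t_0}$. This gives a perturbation $\hat f_\eps$ of $R_nf_{t_0}$. On each branch $g_\eps$ of the return map,
$$\hat f_\eps\circ\pi_\eps=\pi_\eps\circ g_\eps.$$
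Differentiate at $\eps=0$, on a half-open fundamental interval. The velocity is
$$\big((\pi_0'\circ g_0)\,\partial_\eps g_\eps\big)\circ\pi_0^{-1}+Lw,\qquad w=(\partial_\eps\pi_\eps)\circ\pi_0^{-1}.$$
The first term has a strict, constant sign, and $w$ is bounded and Borel. By Lemma~\ref{lemMeasure}, $\hat f_\eps$ is transverse.

The same holds at level $n+k$. By \eqref{An}, $A_n(\rho)=A_{n+k}(\rho)$, and $A_n(p_j/q_j)=A_{n+k}(p_{j+k}/q_{j+k})$ for large $j$. Apply Proposition~\ref{propKappa} to these two perturbations and pass to the closure of $\cI$. For some $\kappa\neq0$, the endpoints of $\Delta_j-t_0$ are $\kappa+o(1)$ times those of $\Delta_{j+k}-t_0$.

By Lemma~\ref{lemCatch}, $|\Delta_j|\gtrsim\mathrm{dist}(t_0,\Delta_j)$. So $|\Delta_j|/|\Delta_{j+k}|\to|\kappa|$, and $|\kappa|>1$ by \eqref{porous} and \eqref{width}. For the same reason, Theorem~\ref{thmPar} gives $|\Phi(\Delta_j)|/|\Delta_j|\to\Phi'(t_0)$. Hence the limit is the same in all families.
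\end{proof}

\subsection{Uniform estimates}

Suppose now that the family has negative Schwarzian derivative. By Fact~\ref{factReal}(b) and (c), $\Sigma_0\asymp a_1^3$ and $\Sigma_{n+1}\asymp a_{n+2}^3\Sigma_n$. Therefore
\begin{equation}\label{cubic}
|J_{(a)}|\asymp a^{-3},\qquad|J_{wa}|\asymp a^{-3}|J_w| .
\end{equation}
For an arbitrary word $w$, let $\lambda(w)$ be the value of $|J_{2w}|/|J_{(2)}|$ in the model family \eqref{model}. The next proposition says that, up to a small error in the exponent, every $J_u$ in every family is subdivided in the same way.

\begin{prop}\label{propUniform}
For each $\eps>0$ there is $C$ such that, for all words $u$ beginning with $a_1\geq2$ and all words $w$,
$$C^{-1}\lambda(w)^{1+\eps}\le\frac{|J_{uw}|}{|J_u|}\le C\lambda(w)^{1-\eps}.$$
\end{prop}
\begin{proof}
Put $S_{n,j}(f):=\Sigma_{n+j}(f)/\Sigma_n(f)$. Applying Fact~\ref{factReal}(b) at levels $n$ and $n+1$,
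\begin{equation}\label{Snj}
S_{n,j}(f)\asymp\sum_{I\in\cP_{n+j},\ I\subset I_n\cup I_{n+1}}\frac{t_n}{|I|} .
\end{equation}
Let $f,\tilde f$ belong to either of the two families, and suppose $R_nf$ and $R_{n'}\tilde f$ have the same irrational rotation number. By Lemma~\ref{lemCatch}, it suffices to bound
$$\phi(j):=\log S_{n,j}(f)-(1+\eps)\log S_{n',j}(\tilde f)$$
from above, independently of $f,\tilde f,n,n'$ and $j$. We have $\phi(0)=0$ and
\begin{equation}\label{increment}
\phi(j+1)-\phi(j)\le C-3\eps\log a_{n+j+2}.
\end{equation}

Suppose that $\phi(m)\to\infty$ along a sequence of choices of $f,\tilde f,n,n',m$. Add to $n$ and $n'$, and subtract from $m$, the last $j\le m$ with $\phi(j)\le\phi(m)/2$. By \eqref{increment}, we then have $n,n',m\to\infty$, and the new $\phi$ is non-negative on $[0,m]$.

Now \eqref{increment} bounds $a_{n+j+2}$ for each fixed $j$. Along a subsequence, the rotation numbers of the return maps therefore converge to an irrational number. Rescale both return intervals affinely to unit length, oriented as in \S\ref{sReturn}. By Lemma~\ref{lemSmooth}, the diffeomorphic parts of the branches and the gluing maps converge in $C^\infty$ along a further subsequence. Gluing the limits gives two critical circle maps of order $\ell$ with the same irrational rotation number.

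The atoms in \eqref{Snj} are bounded by preimages of $0$ under the return map. So the sums \eqref{Snj} converge, for each $j$, to the corresponding sums $S_j$ and $\tilde S_j$ for the limit maps. As $\phi\ge0$, we have $S_j\gtrsim\tilde S_j^{1+\eps}$ for all $j$. But Theorem~\ref{thmRig} gives $S_j\asymp\tilde S_j$, and $\tilde S_j\to\infty$. This is a contradiction.
\end{proof}

\subsection{Dimension}

Define
$$D_\ell:=\inf\Big\{s>0:\sum_w\lambda(w)^s<\infty\Big\}.$$
By \eqref{porous} and \eqref{cubic}, for $s<1$ close to $1$ we have $\sum_a\lambda(wa)^s\le(1-\frac c2)\lambda(w)^s$ for all $w$. By \eqref{cubic}, for $s>\frac13$ close to $\frac13$ we have $\sum_a\lambda(wa)^s\ge\lambda(w)^s$ for all $w$. Hence $\frac13<D_\ell<1$.

\begin{proof}[Proof of Theorem~\ref{thmDim}]
Assume first that the family has negative Schwarzian derivative. Let $\mathcal N(\eps)$ be the number of steps wider than $\eps$.

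Let $D_\ell<s<1$. Proposition~\ref{propUniform}, with $u$ of length one, and \eqref{cubic} give $\sum_w|J_w|^s<\infty$. By \eqref{width}, $\sum|\Delta|^s<\infty$, the sum being over all steps. So $\mathcal N(\eps)\lesssim\eps^{-s}$, and the steps of width at most $\eps$ have total length $O(\eps^{1-s})$. As $\cI$ has measure zero, its $\eps$-neighbourhood has measure $O(\eps^{1-s})$. The upper box dimension of $\cI$ is thus at most $D_\ell$.

Now let $0<s<D_\ell$ and $\gamma>0$. By \eqref{porous}, words with $\lambda(w)\ge\eta$ have length $O(\log\frac1\eta)$. So there are arbitrarily small $\eta$ for which some set $\mathcal W$ of at least $\eta^{-s}$ words, all of one length, satisfies $\lambda\ge\eta$. If $\eta$ is small enough, repeated use of Proposition~\ref{propUniform} gives
$$|J_{2w_1\cdots w_k}|\ge|J_{(2)}|\,\eta^{(1+\gamma)k}\qquad(w_1,\dots,w_k\in\mathcal W).$$
For each $k$ these are $(\#\mathcal W)^k\geq\eta^{-sk}$ intervals with disjoint interiors. Giving them equal masses defines a probability measure on $\cI$, under which any interval of length $|J_{(2)}|\eta^{(1+\gamma)k}$ has mass at most $3\eta^{sk}$. The mass distribution principle and \eqref{width} give
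$$\hd(\cI)\ge\frac s{1+\gamma},\qquad\liminf_{\eps\to0}\frac{\log\mathcal N(\eps)}{\log(1/\eps)}\ge\frac s{1+\gamma}.$$

Thus both dimensions equal $D_\ell$, and $\mathcal N(\eps)=\eps^{-D_\ell+o(1)}$. The steps with widths in $(\eps^{1+\gamma},\eps]$ then have total length at least $\eps^{(1+\gamma)(1-D_\ell)+o(1)}$. This completes the estimate of the uncovered length.

Finally, take any family of order $\ell$ and compare it with the model family. By Theorem~\ref{thmPar}, $\cI$ is a countable union of sets on which $\Phi$ is bi-Lipschitz. Hence $\hd(\cI)=\hd(\Phi(\cI))=D_\ell$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avi} A.~Avila. On rigidity of critical circle maps. \emph{Bull. Braz. Math. Soc.} 44 (2013).

\bibitem{DM} N.~Dobbs and N.~Mihalache. Diabolical entropy. \emph{Comm. Math. Phys.} 365 (2019); arXiv:1610.02563.

\bibitem{DY} R.~Douady and J.-C.~Yoccoz. Nombre de rotation des diff\'eomorphismes du cercle et mesures automorphes. \emph{Regul. Chaotic Dyn.} 4 (1999).

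\bibitem{dFG} E.~de Faria and P.~Guarino. \emph{Dynamics of Circle Mappings}. IMPA Monographs, Springer, 2024.

\bibitem{dFdM} E.~de Faria and W.~de Melo. Rigidity of critical circle mappings. I, \emph{J. Eur. Math. Soc.} 1 (1999); II, \emph{J. Amer. Math. Soc.} 13 (2000).

\bibitem{FKS} M.~Feigenbaum, L.~Kadanoff and S.~Shenker. Quasiperiodicity in dissipative systems: a renormalization group analysis. \emph{Physica D} 5 (1982).

\bibitem{GY} I.~Gorbovickis and M.~Yampolsky. Rigidity, universality, and hyperbolicity of renormalization for critical circle maps with non-integer exponents. \emph{Ergodic Theory Dynam. Systems} 40 (2020).

\bibitem{GS} J.~Graczyk and G.~\Sw. Critical circle maps near bifurcation. \emph{Comm. Math. Phys.} 176 (1996).

\bibitem{GMdM} P.~Guarino, M.~Martens and W.~de Melo. Rigidity of critical circle maps. \emph{Duke Math. J.} 167 (2018).

\bibitem{GdM} P.~Guarino and W.~de Melo. Rigidity of smooth critical circle maps. \emph{J. Eur. Math. Soc.} 19 (2017).

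\bibitem{JBB} M.~H.~Jensen, P.~Bak and T.~Bohr. Complete devil's staircase, fractal dimension, and universality of mode-locking structure in the circle map. \emph{Phys. Rev. Lett.} 50 (1983).

\bibitem{KT} K.~Khanin and A.~Teplinsky. Robust rigidity for circle diffeomorphisms with singularities. \emph{Invent. Math.} 169 (2007).

\bibitem{LSvS} G.~Levin, W.~Shen and S.~van Strien. Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps. \emph{Nonlinearity} 33 (2020).

\bibitem{NV} S.~Nag and A.~Verjovsky. $\mathrm{Diff}(S^1)$ and the Teichm\"uller spaces. \emph{Comm. Math. Phys.} 130 (1990).

\bibitem{ORSS} S.~Ostlund, D.~Rand, J.~Sethna and E.~Siggia. Universal properties of the transition from quasi-periodicity to chaos in dissipative systems. \emph{Physica D} 8 (1983).

\bibitem{She} S.~Shenker. Scaling behavior in a map of a circle onto itself: empirical results. \emph{Physica D} 5 (1982).

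\bibitem{Swi} G.~\Sw. Rational rotation numbers for maps of the circle. \emph{Comm. Math. Phys.} 119 (1988).

\bibitem{Wid} K.-O.~Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5 (1971).

\bibitem{Yam} M.~Yampolsky. Hyperbolicity of renormalization of critical circle maps. \emph{Publ. Math. IH\'ES} 96 (2003).

\bibitem{Yoc} J.-C.~Yoccoz. Il n'y a pas de contre-exemple de Denjoy analytique. \emph{C. R. Acad. Sci. Paris} 298 (1984).

\end{thebibliography}

\end{document}
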